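\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\ep{\varepsilon}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cB{\mathcal{B}}

\title{Finite time blow--up for the GOY and Sabra shell models,
  up to the critical dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove that the inviscid GOY and Sabra models of turbulence, with
  their standard parameters, blow up in finite time from initial
  conditions with finitely many non--zero modes. The singularity is
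  asymptotically self--similar and survives a weak dissipation. If the
  shells are spaced closely enough, it survives any prescribed
  supercritical power, including the one given by the scaling of the
  three--dimensional Navier--Stokes equations. For a suitable coupling
  it survives a dissipation that is supercritical only by a power of
  the logarithm.
\end{abstract}

\section{Introduction}

How much dissipation does it take to stop an energy cascade? The energy
estimate gives a sufficient amount, the critical one, and
Tao~\cite{Tao2009} showed that a logarithmic factor can be spared.
Barbato, Morandin and Romito obtained the larger factor that he had
conjectured, first for a dyadic model~\cite{BMRdyadic} and then for the
hyper--dissipative Navier--Stokes system~\cite{BMRns}. If the
non--linearity on the $n$th shell has strength $k_n$, their theorems say
that damping at rate $k_n/g_n$ is enough when $\sum_ng_n^{-1}=\infty$.

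These proofs use little beyond conservation of energy, and they also
cover the two shell models on which most of the physics literature is
based, the GOY model~\cite{Gledzer,OhkYam} and the Sabra
model~\cite{Sabra}. For these two models it has not been known, as far as
we are aware, whether \emph{any} dissipation is needed. Constantin, Levant
and Titi~\cite{CLT} proved local well--posedness and a blow--up criterion
for the inviscid Sabra model, and left open whether singularities occur
in the three--dimensional regime of the parameters.

In this paper we show that they do (Theorem~\ref{thm:main}). We also show
that no power below the critical one gives regularity for all shell
spacings, and that the family contains models that blow up under the
damping $k_n/n^\kappa$, for some $\kappa$. There is no external force,
and the proofs do not use a computer.

\subsection{The model}

Fix $\lambda>1$, $\ep\in[0,1)$ and damping rates $\nu_n\geq0$, and put
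$k_n=\lambda^n$ and $\alpha=1-\ep$. The Sabra and GOY models are,
respectively,
\begin{align*}
  u_n'&=i\bigl(k_{n+1}\bar u_{n+1}u_{n+2}-\ep k_n\bar u_{n-1}u_{n+1}
        +\alpha k_{n-1}u_{n-2}u_{n-1}\bigr)-\nu_nu_n,\\
  u_n'&=i\bigl(k_{n+1}\bar u_{n+1}\bar u_{n+2}-\ep k_n\bar u_{n-1}\bar u_{n+1}
        -\alpha k_{n-1}\bar u_{n-2}\bar u_{n-1}\bigr)-\nu_nu_n,
\end{align*}
for $n\geq1$, with $u_{-1}=u_0=0$. Setting $u_n=-iX_n$ in the first and
$u_n=iX_n$ in the second, with $X_n$ real, we obtain in both cases
\begin{equation}\label{e:main}
  X_n'=\alpha k_{n-1}X_{n-2}X_{n-1}+\ep k_nX_{n-1}X_{n+1}
       -k_{n+1}X_{n+1}X_{n+2}-\nu_nX_n,\qquad n\geq1,
\end{equation}
with $X_{-1}=X_0=0$. It is therefore enough to study~\eqref{e:main}.

The non--linearity preserves phase space volume, the energy
$\sum_n|u_n|^2$, and the indefinite form $\sum_n(-1/\alpha)^n|u_n|^2$.
Suppose that the $n$th shell has wavenumber $\Lambda^n$ and that
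$\lambda=\Lambda^\beta$, where $\beta\geq1$ measures intermittency. The
second invariant is then the helicity if $\ep=1-1/\Lambda$. The standard
parameters are $\Lambda=2$ and $\beta=1$, that is
\[
  \lambda=2,\qquad\ep=\tfrac12.
\]
A damping $\nu_n=\nu k_n^\theta$ is critical for $\theta=1$. The
three--dimensional Navier--Stokes equations, with the largest
intermittency they allow, correspond to $\beta=\frac52$ and
$\theta=\frac45$.

\subsection{Earlier work on blow--up}

The dyadic model of Katz and Pavlovi\'c blows up without
viscosity~\cite{KatPav,KisZla} and for $\theta<\frac23$~\cite{Ches},
while its positive solutions are regular in the Navier--Stokes
scaling~\cite{BMRsmooth}. Tao~\cite{Tao2016} designed a vector--valued
dyadic system that blows up in that scaling, and Palasek~\cite{Palasek}
obtained blow--up for a forced Obukhov model with super--exponentially
spaced shells. See also~\cite{CDP,Zhang} and the survey~\cite{CDF}.
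The classical blow--up proofs rely on terms of the form $X_{n-1}^2$,
which push energy in one direction. System~\eqref{e:main} has no such
term and does not preserve positivity. The recent construction of
singularities for the forced Navier--Stokes
equations~\cite{OpenAI,LeiRen} uses the geometry of the flow and does
not bear on these models.

On the numerical side the picture is well established. Dombre and
Gilson~\cite{DomGil} found that singularities of the GOY model are
travelling waves in suitable variables. Mailybaev~\cite{Mai} developed
this description and computed, for the standard Sabra model, amplitudes
of order $k_n^{-y}$ with $y\approx0.28$. Campolina, Simonnet and
Thalabard~\cite{CST} studied the profiles numerically as homoclinic
orbits. Pulses for closely spaced shells were investigated
in~\cite{ABJNO}. We take the self--similar ansatz from these works.

\subsection{The idea of the proof}

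Let $\nu_n=0$, and let $\Pi_n$ be the time integral of
$2k_nX_{n-1}X_nX_{n+1}$. A shell that was initially empty satisfies
\[
  X_n^2=\alpha\Pi_{n-1}+\ep\Pi_n-\Pi_{n+1}.
\]
Integrated fluxes of this kind drive the recursion of~\cite{BMRdyadic}.
We use them as unknowns. For a self--similar cascade that leaves some
energy behind, $\Pi_n$ decreases with $n$. The right--hand side above
is then positive, so the sign problem disappears.

The remaining difficulty is that the profile equation also has slowly
decaying solutions, with $X_n\approx k_n^{-1}$ ahead of the front. These
do not come from smooth data. We exclude them by adding an obstacle that
forces $\Pi_n'/\Pi_n$ to grow geometrically in $n$. A minimum principle
(Lemma~\ref{l:minimum}) then shows that the obstacle is never active.

For $\lambda$ close to $1$ we perturb instead a solitary wave of the
lattice with $\lambda=1$. Its non--degeneracy follows from conservation
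of energy (Lemma~\ref{l:nondeg}). In both regimes a stable manifold
argument turns the profile into a solution of~\eqref{e:main}.

\section{Preliminaries}

\subsection{Basic definitions}

Let $\|x\|_{H^s}^2=\sum_nk_n^{2s}|x_n|^2$. A sequence is \emph{smooth} if
it lies in $H^s$ for every $s$. In the variables $v_n=k_nX_n$,
system~\eqref{e:main} reads $v_n'=\cQ(v)_n-\nu_nv_n$, where
\[
  \cQ(v)_n=\alpha\lambda^2v_{n-2}v_{n-1}+\ep v_{n-1}v_{n+1}
           -\lambda^{-2}v_{n+1}v_{n+2}.
\]
The same formula, with $n$ replaced by $\tau\in\R$, defines $\cQ(w)$ for
a function $w$ on $\R$.

\begin{defn}\label{d:profile}
A \emph{profile} is a pair $(w,d)$, with $d>0$ and $w\in C^1(\R)$, such
that
\begin{equation}\label{e:profile}
  d\,w-w'=\cQ(w),
\end{equation}
$w>0$ on $[0,1]$, $w$ decays exponentially at $-\infty$, and $w$ decays
faster than every exponential at $+\infty$. Its \emph{exponent} is
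$y=1-d/\log\lambda$.
\end{defn}

A profile gives a self--similar solution of $v'=\cQ(v)$ on the whole
lattice, namely
\begin{equation}\label{e:selfsim}
  \bar v_n(t)=\frac1{d\,|t|}\,w\Bigl(n+\frac{\log|t|}d\Bigr),
  \qquad n\in\Z,\quad t<0.
\end{equation}

\subsection{Local existence and uniqueness}

\begin{prp}\label{p:local}
For each smooth initial condition there is a unique maximal solution
of~\eqref{e:main} for which $\sup_nk_n|X_n|$ is locally bounded in time.
It is smooth on its interval of existence, and its energy is
non--increasing. The same holds for the two complex models.
\end{prp}

\begin{proof}
The map $\cQ$ is quadratic and bounded on $\ell^\infty$, and
$0\leq e^{-\nu_nt}\leq1$. Duhamel's formula and the contraction principle
give existence and uniqueness. With the weights
$\rho_n=\min\{k_n^s,N\}$ we have
$\|\rho\cQ(v)\|_\infty\leq C_s\|v\|_\infty\|\rho v\|_\infty$, uniformly
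in $N$. Smoothness follows from Gronwall's lemma as $N\to\infty$, and it
justifies the energy balance.
\end{proof}

\section{The main result}

The following theorem is a consequence of the existence of profiles
(Propositions~\ref{p:standard} and~\ref{p:close}) and of
Theorem~\ref{thm:gen}, which applies to an arbitrary profile.

\begin{thm}\label{thm:main}
There are absolute constants $\lambda_0>1$ and $C_0$ such that a profile
exists in each of the following cases, with exponent $y$ as indicated.
\begin{enumerate}[(i)]
\item $\lambda\geq2$ and $\frac12\leq\ep\leq1-\frac1\lambda$. Here
  $0<y<1$.
\item $1<\lambda\leq\lambda_0$ and $0\leq\ep\leq1-\frac1\lambda$. Here
  $0\leq y\leq C_0\log\lambda$.
\item $1<\lambda\leq\lambda_0$ and $\ep=\ep_*(\lambda)$, for a suitable
  $\ep_*(\lambda)\in(0,1)$. Here $y=0$.
\end{enumerate}
In each case there is $\kappa>0$ with the following property. If
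\[
  0\leq\nu_n\leq C\,k_n^{1-y}n^{-\kappa},\qquad n\geq1,
\]
for some $C$, then there is a finitely supported initial condition whose
solution of~\eqref{e:main} is smooth on a bounded interval $[0,T)$ and
satisfies
\begin{equation}\label{e:rate}
  \liminf_{t\uparrow T}\,(T-t)^{\frac{s-y}{1-y}}\|X(t)\|_{H^s}>0
  \qquad\text{for every }s\geq y.
\end{equation}
\end{thm}

Case (i) contains the standard GOY and Sabra models, and all the models
that conserve helicity and have $\Lambda\geq2$, $\beta\geq1$. The choice
$\nu_n=0$ is always allowed.

\subsection{A profile for the standard model}

In this subsection $\lambda\geq2$ and $1/\lambda\leq\alpha\leq1/2$. The
unknown $d$ enters through $q=e^d>1$. We set
\[
  z=\min\Bigl\{\frac{q^2}{\lambda^2},\frac{19}{20}\Bigr\},
\]
and show at the end that the cut--off is not reached. For a function $f$
on $[0,\infty)$ and $l\in\Z$ we write $f_l(x)=f(q^lx)$.

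Let $W:[0,\infty)\to[0,1]$ be continuous and non--increasing, with
$W(0)=1$. Define
\[
  P=W^2,\qquad E=\frac\alpha zP_{-1}+\ep P-zP_1,\qquad
  p=\frac{zP_1}P,\qquad b=\alpha+p_{-1}(\ep-p),
\]
with $p=0$ where $P=0$. The functions $P$, $E$ and $p$ represent $\Pi_n$,
$X_n^2$ and $\Pi_{n+1}/\Pi_n$. We have $E=bP_{-1}/z$, and
$\alpha/20\leq b\leq1$ because $0\leq p\leq z$. Where $W>0$, put
\[
  S=\frac{\sqrt{E_{-1}EE_1}}W.
\]
With $c_*=(\alpha/20)^{3/2}$ and $C_*=\lambda^3$,
\begin{equation}\label{e:Sbound}
  c_*W_{-2}W_{-1}\leq S\leq C_*W_{-2}W_{-1}.
\end{equation}
We look for a positive, rapidly decaying solution of $W'=-S$.

Let $\vartheta=\min\{\alpha,1/200\}$ and fix $\eta>0$ so small that
\begin{equation}\label{e:eta}
  e^{4\eta}\leq\frac{15}{14},\qquad
  \frac{2+0.88\,\alpha}{1+4\eta/\vartheta}\geq2+\frac\alpha2.
\end{equation}
Set $\gamma=e^\eta$, $q_-=e^{\eta(1+\alpha/8)}$ and $q_+=10C_*/c_*$. For
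$q\in[q_-,q_+]$ the obstacle is introduced by replacing $S$ with
\[
  \Sigma=\sup_{k\geq0}\Bigl(\frac\gamma q\Bigr)^kS_{-k}\frac W{W_{-k}}.
\]
Then $S\leq\Sigma\leq C_*$. Since $\gamma<q_-$, the function $\Sigma$ is
continuous where $W>0$.

\begin{lem}\label{l:minimum}
Let $q\in[q_-,q_+]$ and $0<x^*<\infty$. Suppose that $W>0$ and
$W'=-\Sigma$ on $[0,x^*)$, and that $W=0$ on $[x^*,\infty)$. Then $q>q_-$.
Moreover $\Sigma=S$ on $(0,x^*)$, and the function $H=2xS/W$ satisfies
$H\geq\gamma H_{-1}$ there.
\end{lem}

\begin{proof}
Write $D=x\frac d{dx}$ and $\bar x=x^*/q$. All integrals in this proof
are taken with respect to $dx/x$. On $(0,x^*)$ the function $h=-DP/P$
equals $\sup_k\gamma^kH_{-k}$. Hence on $(0,\bar x)$,
\begin{equation}\label{e:psi}
  h_1=\max\{H_1,\gamma h\},\qquad
  \psi:=-D\log p=h_1-h\geq\eta h.
\end{equation}
In particular $p$ is non--increasing. It is of class $C^1$ and vanishes
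on $[\bar x,\infty)$. On $(0,\bar x)$ define $Y=\log(H_1/H)$, so that
\begin{equation}\label{e:Y}
  e^{2Y}=\frac{q^2}z\cdot\frac{p_{-2}p_{-1}}{b_{-1}}\cdot\frac{b_2}p.
\end{equation}
As $x\to0$ we have $Y\to\log q$. As $x\to\bar x$ we have $Y\to+\infty$
and $P_1Y\to0$. Thus $m=\inf Y$ is finite. All the assertions follow once
we prove
\begin{equation}\label{e:claim}
  m\geq\eta(1+\alpha/4).
\end{equation}
We may assume $m<2\eta$. Fix a point $x$ with $Y(x)<2\eta$.

\smallskip\noindent\emph{Step 1: $p<3\alpha/5$ on $[x,\infty)$.}
Let $B(u)=\alpha+u(\ep-u)=(1-u)(\alpha+u)$. The function
$uv/(\alpha+u(\ep-v))$ increases in both variables on $[0,z]^2$, so
$p_{-2}p_{-1}/b_{-1}\geq p^2/B(p)$. Since $B$ is concave,
$b_2\geq B(p_1)\geq\min\{\alpha,B(p)\}$. Therefore
\[
  e^{2Y}\geq\lambda^2p\,\min\Bigl\{1,\frac\alpha{B(p)}\Bigr\}.
\]
The right--hand side increases with $p$. As
$\lambda^2\alpha\geq1/\alpha\geq2$, its value at $p=3\alpha/5$ is at least
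\[
  \min\Bigl\{\frac65,\ \frac3{8\alpha(1-3\alpha/5)}\Bigr\}\geq\frac{15}{14}.
\]
By~\eqref{e:eta}, $p(x)<3\alpha/5$, and $p$ is non--increasing. Note that
$3\alpha/5\leq0.3<\ep$.

\smallskip\noindent\emph{Step 2: a positive functional.}
Differentiating~\eqref{e:Y} gives $-2DY=N[\psi]-2\psi$, where
\[
  N[f]=\frac\alpha{b_{-1}}f_{-2}
       +\Bigl(1+\frac{p_{-2}p_{-1}}{b_{-1}}\Bigr)f_{-1}+f
       +\frac{p_1(\ep-p_2)}{b_2}f_1-\frac{p_1p_2}{b_2}f_2.
\]
A term is omitted where its coefficient vanishes, so only the values of
$f$ on $(0,\bar x)$ are used. Let $I[f]=\int_x^{\bar x}P_1N[f]$. We claim
that, if $f\geq0$ is continuous and $P_1f$ is integrable near $\bar x$,
\begin{equation}\label{e:coercive}
  I[f]\geq\vartheta\int_x^{\bar x}P_1(f_{-2}+f_{-1}+f).
\end{equation}
Only the last term of $N[f]$ is negative. After a change of variable its
contribution is $-\int_{q^2x}^{\bar x}(z^2/b)P_1f$, or zero if
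$q^2x\geq\bar x$. On this interval $b\geq B(p)$. After similar changes of
variable, the second, third and fourth terms contribute together at least
\[
  \int_{q^2x}^{\bar x}\Phi(p_1)P_1f,\qquad\text{where}\quad
  \Phi(v)=\frac vz+1+\frac{z(\ep-v)}{\alpha+p(\ep-v)}.
\]
The function $\Phi$ is concave on $[0,p]$, so we estimate it at the end
points. At $v=p$, using $(\alpha+p)+(\ep-p)=1$,
\[
  B(p)\Phi(p)\geq(1-p^2)(\alpha+p)+z(\ep-p)\geq\min\{0.91,z\}.
\]
At $v=0$, using $\ep B(p)-p\geq0.35(\alpha+p)-p\geq-0.04\,\alpha$,
\[
  B(p)\Phi(0)\geq zB(p)\frac{1+\ep p}{\alpha+\ep p}
  =z\Bigl(1+\frac{p(\ep B(p)-p)}{\alpha+\ep p}\Bigr)\geq0.988\,z.
\]
Since $z\leq0.95$, both bounds exceed $1.008\,z^2$. The negative term
therefore absorbs at most the fraction $1/1.008<1-1/200$ of those three
terms. As $\alpha/b_{-1}\geq\alpha$, this proves~\eqref{e:coercive}.

\smallskip\noindent\emph{Step 3: a lower bound for $I[\psi]$.}
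On $[x,\bar x)$ we have $p_1/b_2\leq0.6$ and
$\ep-2p_2\geq1-2.2\,\alpha\geq-0.2\,\alpha$. Expressing each $h_l$
through $h_1$ and the shifts of $\psi$, we find
\begin{align*}
  N[h]&\geq\alpha h_{-2}+h_{-1}+h
        +\frac{p_1}{b_2}\bigl((\ep-2p_2)h_1-p_2\psi_1\bigr)\\
      &\geq(2+0.88\,\alpha)h_1-3(\psi_{-2}+\psi_{-1}+\psi)-p_1\psi_1.
\end{align*}
Now $\int_x^{\bar x}P_1h_1=P_1(x)$. Also
$\int_x^{\bar x}P_1p_1\psi_1\leq\int_x^{\bar x}P_1\psi$, because
$P_1p_1=zP_2$. By~\eqref{e:coercive},
\[
  I[h]\geq(2+0.88\,\alpha)P_1(x)-\frac4\vartheta I[\psi].
\]
On the other hand $I[\psi]\geq\eta I[h]$, by~\eqref{e:psi}
and~\eqref{e:coercive}. With~\eqref{e:eta} this gives
\begin{equation}\label{e:gain}
  I[\psi]\geq\eta(2+\alpha/2)P_1(x).
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
Where $h_1=H_1$ we have $Y\geq\log(h_1/h)\geq\psi/h_1$. Elsewhere
$h_1=\gamma h$, and so $\psi\leq\eta h_1$. In both cases
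$h_1Y-\psi\geq\min\{0,m-\eta\}h_1$. Integrating the identity
\[
  -D(P_1Y)=\tfrac12P_1N[\psi]+P_1(h_1Y-\psi)
\]
from $x$ to $\bar x$ and using~\eqref{e:gain}, we get
\[
  Y(x)\geq\eta(1+\alpha/4)+\min\{0,m-\eta\}.
\]
We may let $Y(x)$ tend to $m$. The resulting inequality is impossible if
$m<\eta$, and it is~\eqref{e:claim} otherwise.
\end{proof}

Next we show that the first zero of $W$ can be placed arbitrarily far
out, by a suitable choice of $q$.

\begin{lem}\label{l:compact}
For every $L\geq5/c_*$ there is a pair $(W,q)$ that satisfies the
assumptions of Lemma~\ref{l:minimum} with $x^*=L$.
\end{lem}

\begin{proof}
For $\delta\in(0,\frac12)$ let $\mathcal W$ be the set of non--increasing
functions $W:[0,L]\to[\delta,1]$ with $W(0)=1$ and Lipschitz constant at
most $C_*$. We extend them by the constant $W(L)$. Consider the map
\[
  (W,q)\longmapsto\Bigl(\max\Bigl\{\delta,1-\int_0^x\Sigma(s)\,ds\Bigr\},\
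  \pi\Bigl(q+1-\delta-\int_0^L\Sigma(s)\,ds\Bigr)\Bigr),
\]
where $\pi$ is the nearest point projection onto $[q_-,q_+]$. It is a
continuous map of the compact convex set $\mathcal W\times[q_-,q_+]$ into
itself, so it has a fixed point.

Let $\Theta_\delta=\int_0^L\Sigma$ at this fixed point. If
$\Theta_\delta>1-\delta$ then $q=q_-$, and if $\Theta_\delta<1-\delta$
then $q=q_+$. The latter cannot happen. Indeed $W\geq\frac12$ on
$[0,1/(2C_*)]$, so for $q=q_+$ the bound~\eqref{e:Sbound} gives
$\Sigma\geq c_*/4$ on $[0,5/c_*]$, and then $\Theta_\delta\geq5/4$. Thus
$W(L)=\delta$.

Let $\delta\to0$ along a sequence for which the fixed points converge
uniformly. The limit $W$ has a first zero $x^*\leq L$, and it solves
$W'=-\Sigma$ on $[0,x^*)$. If $x^*<L$, then~\eqref{e:Sbound} gives
\[
  \liminf\Theta_\delta\geq1+c_*\int_{x^*}^LW_{-2}W_{-1}\,ds>1.
\]
Hence $q=q_-$, which Lemma~\ref{l:minimum} forbids.
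\end{proof}

\begin{prp}\label{p:standard}
In case (i) of Theorem~\ref{thm:main} there is a positive profile with
$0<y<1$.
\end{prp}

\begin{proof}
The functions of Lemma~\ref{l:compact} solve $W'=-S$, that is
$-xP'/P=H$, on $(0,L)$. We have $H\geq c_*x/2$ for $x\leq1/(2C_*)$.
Iterating $H\geq\gamma H_{-1}$ we get $H\geq cx^\sigma$ for larger $x$,
with $\sigma=\eta/\log q_+$. Hence $P\leq C\exp(-cx^\sigma)$, with
constants independent of $L$.

Let $L\to\infty$ along a sequence for which $q$ converges and $W$
converges locally uniformly. The limit has no zero. Otherwise, as at the
end of the previous proof, the integrals $\int_0^LS$, which equal $1$,
would have lower limit larger than $1$. So the limit satisfies the decay
bound and
\[
  P'=-2U_{-1}UU_1\quad\text{on }[0,\infty),\qquad\text{where }U=\sqrt E>0.
\]
Differentiating the definition of $E$ and dividing by $2U$, we obtain
\begin{equation}\label{e:U}
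  -U'=\frac\alpha{zq}U_{-2}U_{-1}+\ep U_{-1}U_1-zq\,U_1U_2.
\end{equation}

It remains to remove the cut--off in $z$. Integrating~\eqref{e:U} over
$(0,\infty)$ gives
\[
  U(0)=\Bigl(\frac{\alpha q}z-z\Bigr)\int_0^\infty UU_1\,dx
       +\ep\int_0^\infty U_{-1}U_1\,dx.
\]
Both integrals are at least $1/(2\sup U)$, since
$2\int_0^\infty U_{-1}UU_1\,dx=P(0)=1$. Moreover
$\alpha q/z\geq\alpha\lambda z^{-1/2}\geq z^{-1/2}$. Therefore
\begin{equation}\label{e:loss}
  2U(0)\sup U\geq z^{-1/2}-z+\tfrac12.
\end{equation}
We know that $U(0)^2=(1-z)(\alpha+z)/z$ and $\sup U^2\leq\alpha/z+\ep$.
If $z=0.95$, the left--hand side of~\eqref{e:loss} is less than $0.56$
and the right--hand side is greater than $0.57$. So $z=q^2/\lambda^2<1$.

With this value of $z$, equation~\eqref{e:U} says that $d=\log q$ and
$w(\tau)=d\,q^\tau U(q^\tau)$ solve~\eqref{e:profile}. The decay of $w$
follows from that of $P$, and $0<y<1$ because $1<q<\lambda$.
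\end{proof}

\subsection{Profiles for closely spaced shells}

In this subsection functions are defined on $\R$ and
$f_l(\tau)=f(\tau+l)$. We write
\[
  \cK(f,g)(\tau)=\int_{\tau-2}^{\tau+1}fg_1,\qquad J[f]=f_{-1}ff_1.
\]
For $\lambda=1$, $\ep=0$ and $d=0$, the integrated form
of~\eqref{e:profile} is $w=\cK(w,w)$. We solve it in a cone of even
decreasing functions, as is customary for solitary waves~\cite{BBB}.

\begin{lem}\label{l:soliton}
There is a smooth, positive, even solution of $V=\cK(V,V)$. It is
non--increasing on $[0,\infty)$, it decays faster than every exponential
together with its derivatives, and
\begin{equation}\label{e:Venergy}
  V(\tau)^2=2\int_{\tau-1}^{\tau+1}J[V].
\end{equation}
\end{lem}

\begin{proof}
For $L\geq3$ consider the continuous, non--negative, even functions on
$[-L,L]$ that are non--increasing on $[0,L]$, with $V(0)=1$ and
$V(\frac32)\geq\frac12$. Extend them by zero. For such $V$ the function
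$\cK(V,V)$ is even, and its derivative $V_1V_2-V_{-2}V_{-1}$ lies in
$[-1,0]$ for $\tau\geq0$. Its value $c$ at $0$ lies in $[\frac12,3]$. Its
value at $\frac32$ is at least $c/2$, because $VV_1$ is symmetric about
$-\frac12$. Schauder's theorem gives a solution of $cV=\cK(V,V)$ on
$[-L,L]$.

This solution satisfies $c(V^2)'=2(J[V]_1-J[V]_{-1})$ on $(-L,L)$, and
$J[V]=0$ beyond $L-1$. Integrating from $\tau\geq0$ to $L$,
\begin{equation}\label{e:Vineq}
  cV(\tau)^2\geq2\int_{\tau-1}^{\tau+1}J[V].
\end{equation}
As $L\to\infty$ a subsequence converges to a solution on $\R$ that still
satisfies~\eqref{e:Vineq}. Its limit $V_\infty$ at infinity obeys both
$cV_\infty=3V_\infty^2$ and $cV_\infty^2\geq4V_\infty^3$, so
$V_\infty=0$.

The bound $cV(\tau)\leq3V(\tau-2)^2$ for $\tau\geq2$ now gives the decay.
At a first zero of $V$ the integral $\cK(V,V)$ would be positive, so
$V>0$. Finally we replace $V$ with $V/c$ and integrate the identity for
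$(V^2)'$ up to infinity, which gives~\eqref{e:Venergy}.
\end{proof}

Let $\cL f=f-\cK(V,f)-\cK(f,V)$.

\begin{lem}\label{l:nondeg}
The map $(f,\mu)\mapsto(\cL f+\mu V',\int fV')$ is an isomorphism of
$C_b(\R)\times\R$.
\end{lem}

\begin{proof}
The map is a compact perturbation of the identity, so it suffices to
prove that it is injective. For $f\in C_b^1$ let
$\omega[f]=f'V-fV'=V^2(f/V)'$. This function is integrable, and
$\int\omega[f]=-2\int fV'$.

Put $a=VV_1$, $F=f/V+f_1/V_1$ and $g=f-\cL f$. Then $V(\tau)$ and
$g(\tau)$ are the integrals of $a$ and $aF$ over $[\tau-2,\tau+1]$. Hence
\[
  \omega[g](\tau)=\int K(\tau,s)F'(s)\,ds,\qquad
  K(\tau,s)=a(\tau+1)\int_{\tau-2}^sa+a(\tau-2)\int_s^{\tau+1}a,
\]
where $K$ is set to zero unless $\tau-2<s<\tau+1$. We have
$\int K(\tau,s)\,d\tau=2G(s)$, where $G(s)$ is the integral of
$a(s')a(s'')$ over $\{s'<s<s''<s'+3\}$. Moreover
\[
  G'=a\,(V_2-V_{-1})=J[V]_1-J[V],\qquad\text{so}\qquad
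  G(s)=\int_s^{s+1}J[V].
\]
It follows that
\[
  \omega[g](\tau)=\int\mathcal T(\tau,s)\,\omega[f](s)\,ds,\qquad
  \mathcal T(\tau,s)=\frac{K(\tau,s)+K(\tau,s-1)}{V(s)^2}.
\]
The kernel $\mathcal T$ is positive for $|\tau-s|<2$ and zero otherwise.
By~\eqref{e:Venergy}, $\int\mathcal T(\tau,s)\,d\tau=1$ for every $s$. In
particular $\int V'\cL f=0$.

Suppose now that $\cL f+\mu V'=0$ and $\int fV'=0$. Then $f\in C_b^1$,
and testing with $V'$ gives $\mu=0$. So $\omega=\omega[f]$ satisfies
$\omega=\mathcal T\omega$. The two sides of
$|\omega|\leq\mathcal T|\omega|$ are continuous and have the same
integral, hence they coincide. This shows that the zero set of $\omega$
is open. It is also closed, and it is not empty since $\int\omega=0$.
Thus $\omega\equiv0$ and $f$ is a multiple of $V$. As $\cL V=-V$, we
conclude that $f=0$.
\end{proof}

\begin{prp}\label{p:close}
Let $\ell=\log\lambda$ be small enough. For each $\ep\in[0,\ell]$ there
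is a profile with $|y|\leq C_0\ell$. For some $\ep=\ep_*\in(0,1)$ there
is a profile with $y=0$.
\end{prp}

\begin{proof}
Let $A=\int VV_1$ and $B=\int V_{-1}V_1$. By the symmetry and
monotonicity of $V$,
\[
  A-B=\int_0^\infty(V_{-3/2}-V_{3/2})(V_{-1/2}-V_{1/2})>0.
\]
Set $\bar\ep=2\ell A/(A-B)$, which is larger than $\ell$. We let
$\ep\in[0,\bar\ep]$ and $|d-\ell|\leq\ell/16$. All the estimates below
are uniform in these parameters as $\ell\to0$.

We first solve, for $w=V+f$ with $\int fV'=0$ and for $\mu\in\R$,
\begin{equation}\label{e:LS}
  w(\tau)+\mu V'(\tau)=\int_0^\infty e^{-ds}\cQ(w)(\tau+s)\,ds.
\end{equation}
The right--hand side equals
\begin{multline*}
  \int_{-2}^\infty e^{-ds}\bigl(\alpha\lambda^2e^{-2d}
    -\lambda^{-2}e^d\mathbf 1_{s>1}\bigr)(ww_1)(\tau+s)\,ds\\
  +\ep\int_0^\infty e^{-ds}(w_{-1}w_1)(\tau+s)\,ds.
\end{multline*}
This is $\cK(w,w)+\mathcal R(w)$, where $\mathcal R$ is quadratic, with
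kernels bounded by $C\ell e^{-ds}\mathbf 1_{s>-2}$. So~\eqref{e:LS}
becomes
\begin{equation}\label{e:LS2}
  \cL f+\mu V'=\cK(f,f)+\mathcal R(V+f).
\end{equation}

We use the norm $\|f\|=\sup_\tau e^{3\ell|\tau|/4}|f(\tau)|$. The inverse
given by Lemma~\ref{l:nondeg} is bounded in this norm uniformly in
$\ell$, because $\|f-\cL f\|\leq C\|f\|_\infty$. In $\mathcal R(V+f)$,
the terms that contain $V$ keep the factor $\ell$, thanks to the decay of
$V$. The term quadratic in $f$ is controlled by
$\ell\int_{-2}^\infty e^{-ds+3\ell|s|/4}\,ds\leq C$. Hence the
right--hand side of~\eqref{e:LS2} has norm at most
$C(\ell+\ell\|f\|+\|f\|^2)$, and its differential has norm at most
$C(\ell+\|f\|)$. The contraction principle gives a solution with
$\|f\|+|\mu|\leq C\ell$, which depends continuously on $(d,\ep)$.

If $\mu=0$, then $(w,d)$ is a profile. Indeed~\eqref{e:LS}
implies~\eqref{e:profile}, and $w>0$ on $[0,1]$. The function
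$m(\tau)=\sup_{s\geq\tau}|w(s)|$ tends to zero and satisfies
$m(\tau)\leq Cm(\tau-3)^2$, which gives the required decay at $+\infty$.

It remains to make $\mu$ vanish. By~\eqref{e:LS}, the limit
$w_\infty=\lim_{\tau\to-\infty}e^{-d\tau}w(\tau)$ exists, and
\begin{equation}\label{e:wake}
  w_\infty=\bigl(\alpha\lambda^2e^{-2d}-\lambda^{-2}e^d\bigr)(A+o(1))
           +\ep(B+o(1))=O(\ell).
\end{equation}
Equation~\eqref{e:LS} also gives $d\,w-w'-\cQ(w)=\mu(V''-d\,V')$. We
multiply this by $e^{-2d\tau}w$ and integrate over $\R$. The cubic terms
are integrable because $9\ell/4-2d\geq\ell/8$. With $z=e^{2(d-\ell)}$ we
obtain the energy balance
\begin{equation}\label{e:balance}
  \mu\Bigl(\int(V')^2+o(1)\Bigr)
  =\frac{(1-z)(\alpha+z)}z\Bigl(\int J[V]+o(1)\Bigr)-\frac12w_\infty^2.
\end{equation}
If $C_0$ is a large constant and $\ell$ is small, $\mu$ has opposite
signs at $d=\ell\pm C_0\ell^2$. It vanishes in between, and this proves
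the first statement.

For the second, take $d=\ell$. By~\eqref{e:wake},
$w_\infty=\ell A-\ep(A-B)+o(\ell)$. This is positive at $\ep=0$ and
negative at $\ep=\bar\ep$, so it vanishes at some $\ep_*$. Since $z=1$,
identity~\eqref{e:balance} gives $\mu=0$ there.
\end{proof}

\subsection{Blow--up from finitely many modes}

The solution~\eqref{e:selfsim} lives on the whole lattice and is not
damped. In self--similar variables both discrepancies fade as $t\to0$.
They can be compensated by adjusting finitely many modes of the initial
condition, with no information on the stability of the profile. This
strategy is familiar from the study of self--similar blow--up for PDEs,
see for instance~\cite{MRRS}.

\begin{thm}\label{thm:gen}
Let $(w,d)$ be a profile and $q=e^d$. There is $\kappa>0$ with the
following property. If $0\leq\nu_n\leq Cq^nn^{-\kappa}$ for some $C$,
then~\eqref{e:main} has a smooth solution on some interval $[t_0,0)$,
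finitely supported at time $t_0$, such that
\[
  \lim_{t\uparrow0}\ |t|\sup_{n\geq1}|k_nX_n(t)-\bar v_n(t)|=0.
\]
\end{thm}

\begin{proof}
\emph{The linearized map.}
Let $\cB=c_0(\Z)$ and $(Rv)_n=q^{-1}v_{n+1}$, so that
$R\bar v(t/q)=\bar v(t)$. Let $A(t)$ be the differential of $\cQ$ at
$\bar v(t)$. It is a band matrix whose entries decay exponentially at
$-\infty$ and faster than every exponential at $+\infty$. Let $S(t)$
solve $S'=AS$ with $S(-1)=I$, and put $M=RS(-1/q)$. By self--similarity
$M^r=R^rS(-q^{-r})$ for every integer $r\geq1$.

The operator $M-R$ is compact and $\|R\|=1/q$. So the spectrum of $M$ in
$|\zeta|>1/q$ consists of isolated eigenvalues of finite multiplicity.
Choose $\sigma\in(q^{-1/2},1)$ such that there is none in
$\sigma\leq|\zeta|<1$, and let $\mathsf P$ be the spectral projection for
$|\zeta|\geq1$. It is real and has finite rank. For some $C_1$ and $D$,
and all $l\geq0$,
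\begin{equation}\label{e:dichotomy}
  \|M^l(I-\mathsf P)\|\leq C_1\sigma^l,\qquad
  \|M^{-l}\mathsf P\|\leq C_1(1+l)^D.
\end{equation}

The projection is also bounded from the weaker norm
$\|v\|'=\sup_nq^{-n_+/2}|v_n|$ to $\cB$, where $n_+=\max\{n,0\}$. To see
this, write
\[
  \mathsf P=\frac1{2\pi i}\oint(\zeta-M)^{-1}(M-R)(\zeta-R)^{-1}\,d\zeta
\]
on the boundary of a large annulus with inner radius $\sigma$. The norm
of $R$ with respect to $\|\cdot\|'$ is at most $q^{-1/2}$, and $M-R$ is
bounded from that norm to $\cB$.

Finitely supported sequences are dense in $\cB$. Hence there is a linear
map $\Gamma$ from the range of $\mathsf P$ to such sequences with
$\mathsf P\Gamma=I$. We set $\kappa=2D+4$, and fix $r$ so large that
$\sigma^r\leq\frac14$ and $8C_1q^{-r}\leq\frac12$.

\smallskip\noindent\emph{One step of the true evolution.}
Put $\nu_n=0$ for $n\leq0$. For $j\geq1$ let $\chi$ be multiplication by
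$\mathbf 1_{n+j\geq1}$, and let $\Delta_j$ be multiplication by
$q^{-j}\nu_{n+j}$. The entries of $\Delta_j$ are at most
$Cj^{-\kappa}q^{n_+}$. If $v$ solves
\begin{equation}\label{e:rescaled}
  v'=\chi\cQ(\chi v)-\Delta_jv,\qquad -1\leq t\leq-q^{-r},
\end{equation}
then $X_n(t)=k_n^{-1}q^jv_{n-j}(q^jt)$, $n\geq1$, solves~\eqref{e:main}
on $[-q^{-j},-q^{-j-r}]$.

The function $\bar v$ solves~\eqref{e:rescaled} up to an error
$O(j^{-\kappa})$ in $\cB$. So for large $j$ and
$\|f\|\leq j^{-\kappa/2}$, the solution with $v(-1)=\bar v(-1)+f$ exists
on the whole interval, and $\|v-\bar v\|\leq Cj^{-\kappa/2}$ there.
Define $N_j$ by
\[
  R^rv(-q^{-r})=\bar v(-1)+M^rf+N_j(f).
\]
Then $\|N_j(0)\|\leq Cj^{-\kappa}$.

The differential of $v$ with respect to $f$ is the propagator of
$A-\Delta_j$, up to $O(j^{-\kappa/2})$. Expand this propagator in powers
of $A$ by iterating Duhamel's formula. In every term but the first, each
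factor $e^{-t\Delta_j}$ is adjacent to a factor $A$. Since
$\|A\Delta_j\|+\|\Delta_jA\|\leq Cj^{-\kappa}$, these exponentials can be
replaced by $I$ with a total error $O(j^{-\kappa})$. Thus
\[
  N_j'(f)=R^r\bigl(e^{-(1-q^{-r})\Delta_j}-I\bigr)+O(j^{-\kappa/2}).
\]
The operator in brackets has norm at most $1$ on $\cB$. Since
$1-e^{-x}\leq\sqrt x$, it has norm $O(j^{-\kappa/2})$ from $\cB$ to
$\|\cdot\|'$. For large $j$, therefore,
\begin{equation}\label{e:Lip}
  \|N_j'(f)\|\leq2q^{-r},\qquad
  \|\mathsf PN_j'(f)\|\leq Cj^{-\kappa/2}.
\end{equation}

\smallskip\noindent\emph{Joining the steps.}
Let $j_i=j_0+ir$. We look for $(f_i)_{i\geq0}$ in the unit ball of the
norm $\sup_ij_i^{\kappa/2}\|f_i\|$, such that
\begin{equation}\label{e:recursion}
  f_{i+1}=M^rf_i+g_i,\qquad g_i=N_{j_i}(f_i).
\end{equation}
Choose $\phi\in\cB$ with $\|\phi\|\leq j_0^{-\kappa}$ and
$\bar v(-1)+\phi$ finitely supported. Consider the fixed point problem
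\begin{align*}
  \xi_i&:=-\sum_{l\geq i}M^{-r(l+1-i)}\mathsf Pg_l,\\
  f_i&=\xi_i+M^{ri}(I-\mathsf P)\bigl(\phi+\Gamma(\xi_0-\mathsf P\phi)\bigr)
       +\sum_{l<i}M^{r(i-1-l)}(I-\mathsf P)g_l.
\end{align*}
We have $\sum_{l\geq i}(1+l-i)^Dj_l^{-\kappa}\leq Cj_i^{-1-\kappa/2}$.
By~\eqref{e:dichotomy} and~\eqref{e:Lip}, the first two terms in the
formula for $f_i$ have size and Lipschitz constant $o(1)$ as
$j_0\to\infty$. Once $(j_{i+1}/j_i)^{\kappa/2}\leq2$, the last term has
Lipschitz constant at most $8C_1q^{-r}\leq\frac12$, and its value at zero
is $o(1)$. For large $j_0$ we thus have a contraction of the unit ball.

Its fixed point solves~\eqref{e:recursion}, and
$f_0=\phi+\Gamma(\xi_0-\mathsf P\phi)$. Hence $\bar v(-1)+f_0$ is
finitely supported. By~\eqref{e:recursion}, the solutions
of~\eqref{e:main} on the intervals $[-q^{-j_i},-q^{-j_{i+1}}]$ join
continuously. The resulting solution is smooth by
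Proposition~\ref{p:local}. On the $i$th interval
$|t|\sup_n|k_nX_n-\bar v_n|\leq Cj_i^{-\kappa/2}$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The profiles are given by Propositions~\ref{p:standard}
and~\ref{p:close}, since $1-1/\lambda\leq\log\lambda$. We apply
Theorem~\ref{thm:gen}, noting that $q^n=k_n^{1-y}$. For $t$ near $0$
choose $n$ with $n+d^{-1}\log|t|\in[0,1]$. Then $k_n$ is comparable to
$|t|^{-1/(1-y)}$, and $k_nX_n(t)\geq c/|t|$. This gives~\eqref{e:rate}
after a translation of time. Finally $y\geq0$, because
otherwise~\eqref{e:rate} with $s=0$ would contradict the energy bound.
\end{proof}

\subsection{Additional remarks}

\subsubsection{The Navier--Stokes scaling}

Take $\lambda=\Lambda^{5/2}$, $\ep=1-1/\Lambda$ and
$\nu_n=\nu\Lambda^{2an}$. This is the shell model with energy and
helicity that has the scaling of the three--dimensional equations with
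dissipation $\nu(-\Delta)^a$. For each $a<5/4$, case (ii) gives blow--up
for every $\nu>0$, provided that $\Lambda$ is close enough to $1$. This
includes the ordinary viscosity $a=1$, for which the dyadic model
of~\cite{BMRsmooth} is regular.

\subsubsection{The logarithmically supercritical regime}

Let $\nu_n=k_n/g_n$ with $g_n=n^\rho$. The moduli $|u_n|$ form a shell
solution in the sense of~\cite{BMRns}, so by Theorem~4.1 there, smooth
data stay smooth if $0\leq\rho\leq1$. In case (iii) there is blow--up if
$\rho\geq\kappa$. For these models the transition from regularity to
blow--up therefore takes place within the logarithmic scale. Since $y=0$,
the proof above also shows that
\[
  \inf_N\ \liminf_{t\uparrow T}\sum_{n\geq N}X_n(t)^2>0.
\]
A fixed amount of energy crosses all the shells in finite time. This is
the scenario that the condition $\sum_ng_n^{-1}=\infty$ rules out
in~\cite{BMRdyadic}.

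\subsubsection{What is left open}

We do not treat the range $1<\rho<\kappa$, nor the shell spacings between
those of cases (i) and (ii). We do not prove that the profile is unique,
and so we do not identify its exponent with the value found numerically.
The argument also does not show that the singularity is stable, although
the simulations in~\cite{DomGil,Mai} suggest that it is for the standard
parameters. All the results concern shell models, and they have no direct
consequence for the Navier--Stokes equations.

\end{document}
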